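\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{ex}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathcal D}
\newcommand{\e}{\varepsilon}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\dv}{\operatorname{div}}

\begin{document}

\title[Perturbation theory along Lipschitz flows]{Multiparameter perturbation theory along Lipschitz flows and hyperbolic systems in $L^p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a system $\partial_t+\sum_jA_j(t,x)\partial_{x_j}$ with real analytic coefficients, in any number of variables, is well posed in $L^p$, $p\neq2$, if and only if the matrices $A_j$ commute and are locally uniformly diagonalizable with real eigenvalues. Nothing is assumed about the multiplicities or the discriminant. This extends Brenner's theorem to variable coefficients. It comes from a one-sided regularity property of eigenvectors that holds without blowing up the parameter space.

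The main tool is a finiteness theorem valid in every o-minimal structure: a trajectory of a definable Lipschitz vector field enters a definable set a bounded number of times per unit of time.
\end{abstract}

\maketitle

\section{Introduction}
Perturbation theory asks how well the eigenvalues and the eigenvectors of a matrix can be made to follow the parameters on which it depends. One of the main reasons for asking is the wish to decouple a system
\begin{equation}\label{eq:L}
L=\partial_t+\sum_{j=1}^nA_j(t,x)\,\partial_{x_j}
\end{equation}
into scalar equations. The change of unknowns that does this is built from eigenvectors, and it has to be differentiated.

For analytic Hermitian families with one parameter, Rellich \cite{Re} showed that the eigenvectors can be chosen analytic. With several parameters they need not be continuous. Kurdyka and Paunescu \cite{KP}, Rainer \cite{Ra} and Grandjean \cite{G} recover analyticity after blowings-up. Parusi\'nski and Rond \cite{PR} prove that a normal family is analytically diagonalizable as soon as its discriminant is a monomial times a unit, which blowings-up can always achieve. See \cite{PRa} for a survey. These results do not apply directly to \eqref{eq:L}, because vector fields acquire poles when they are lifted to a blowing-up.

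\medskip
In this paper we stay on the original parameter space and make no assumption on the discriminant. We show, in Theorem \ref{thm:frame}, that a commuting, uniformly diagonalizable, analytic family has a spanning system of eigenvectors satisfying one half of a Lipschitz estimate. It is the half needed for energy inequalities. As a consequence we determine, in Theorem \ref{thm:main}, all analytic systems \eqref{eq:L} that satisfy locally
\begin{equation}\label{eq:est}
\|u(t_2)\|_{L^p}\le C\Big(\|u(t_1)\|_{L^p}+\int_{t_1}^{t_2}\|Lu(t)\|_{L^p}\,dt\Big),\qquad t_1\le t_2,
\end{equation}
for a given $p\ne2$. \emph{They are exactly those for which the $A_j$ commute and are locally uniformly diagonalizable with real eigenvalues.} For instance, if $M(t,z)$ is a real analytic matrix on $\R\times\C$, then $\partial_t+M\partial_z+M^*\partial_{\bar z}$ is well posed in $L^p$, $p\neq2$, if and only if $M$ is normal.

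For constant coefficients this criterion is due to Brenner \cite{B1,B2}. Its necessity passes to variable coefficients by scaling, compare Rauch \cite{Rau}. Sufficiency is the new part. It is classical when the $A_j$ have a smooth common basis of eigenvectors, and it is false for general $C^\infty$ coefficients, see Strang \cite{St}, Tarama \cite{T} and Example \ref{ex:smooth}. The earlier results that we know on variable multiplicities require more structure. In $L^2$ one assumes a Lipschitz symmetrizer \cite{F,M} or a smooth involutive set of multiple characteristics \cite{MN}. The recent $L^p$ estimates of \cite{RS} concern smoothly diagonalizable or triangular symbols. Nishitani \cite{Ni} characterizes $C^\infty$ well-posedness for analytic $2\times2$ systems with $n=1$. The systems considered here may have no continuous symmetrizer, and no continuous choice of eigenvalues (Example \ref{ex:sing}).

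\medskip
The proof follows the algorithm of \cite{PR}: subtract the trace, divide by the size of the matrix, split by Hensel's Lemma, and repeat. In \cite{PR} the size is a monomial and the quotient is analytic. Here the quotient is discontinuous, and we have to bound its variation along characteristics. These are trajectories of vector fields that are subanalytic and Lipschitz, but not analytic.

This leads to our second main result, Theorem \ref{thm:finite}: \emph{in any o-minimal structure and in any dimension, the trajectories of a definable Lipschitz vector field meet a definable set in a uniformly bounded number of arcs per unit of time.} In the plane this belongs to Khovanskii's theory of Rolle leaves \cite{Kh,Sp}. In higher dimension such bounds were known for analytic or polynomial fields \cite{NY} and for piecewise analytic fields \cite{Su}, and finiteness was known for continuous piecewise linear fields \cite{CPS}. Those proofs use the Taylor series of the field. Comte and Yomdin \cite{CY} bound the rotation of trajectories of arbitrary Lipschitz fields. Our argument is an induction on the dimension, based on Gronwall's inequality and a combinatorial lemma.

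Two questions are left open. We do not address the problem, raised in \cite{PR}, of a global \emph{analytic} diagonalization. Nor do we characterize well-posedness in $L^2$ for non-commuting matrices, where uniform diagonalizability of the symbol is not sufficient \cite{M}.

\subsection{Notation and conventions}
We fix an o-minimal expansion of the real field, and \emph{definable} refers to it. The main example is the structure of globally subanalytic sets, in which analytic functions restricted to compact cubes are definable. From \cite{vdD} we use $C^1$ cell decomposition, dimension theory, definable choice, the monotonicity theorem, and the bound on the number of connected components in a definable family.

\emph{All definable data may depend definably on an auxiliary parameter, which we do not write.} The bounds and Lipschitz constants in the hypotheses are assumed to be independent of this parameter, and then so are the constants in the conclusions. ``Boundedly many'' refers to a bound that depends neither on the parameter nor on the curves under consideration.

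A \emph{Lipschitz field} is a bounded definable map $\lambda:\R\times\R^n\to\R^n$ such that $|\lambda(t,x)-\lambda(t,y)|\le\Lambda|x-y|$ for some constant $\Lambda$. A \emph{trajectory} is a Lipschitz curve with $\dot\gamma=\lambda(t,\gamma)$ almost everywhere. Exactly one trajectory passes through each point $(t,x)$. For a function $g(t,x)$ and a curve $\gamma$ we put $g_\gamma(t)=g(t,\gamma(t))$.

We denote by $\D_{d,K}$ the set of $n$-tuples $A=(A_1,\dots,A_n)$ of complex $d\times d$ matrices for which there is a matrix $T$ with $\|T\|,\|T^{-1}\|\le K$ such that all the $TA_jT^{-1}$ are real and diagonal. It is a closed semialgebraic cone, stable under the addition of real scalar tuples. Commuting Hermitian tuples belong to $\D_{d,1}$. We set
$$m(A)=(\operatorname{tr}A_j/d)_j\in\R^n,\qquad A^\circ=A-m(A)I .$$
We write $|\cdot|$ for Euclidean norms and $|\cdot|_p$ for the $\ell^p$ norm. The operators $\nabla$, $\dv$, $\partial_j$ act in $x$, and $\Omega=(0,1)\times\R^n$.

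\section{Finiteness along Lipschitz flows}

\subsection{A lemma on functions of one variable}
A continuous function on a compact interval is \emph{$N$-monotone} if the interval can be cut into at most $N$ subintervals on each of which it is monotone. A function $f\geq0$ is \emph{almost increasing} if $f(s)\le2f(t)$ whenever $s\le t$, and \emph{almost decreasing} if this holds whenever $s\ge t$. Below, $[s,t]$ is the interval between $s$ and $t$, in either order.

\begin{lemma}\label{lem:peaks}
Let $f\ge0$ be continuous on a compact interval $J$. Suppose that for every $s\in J$ there is an $N$-monotone function $f_s$ on $J$ such that
\begin{equation}\label{eq:shadow}
|f(t)-f_s(t)|\le\tfrac15\max_{[s,t]}f\qquad\text{for all }t\in J.
\end{equation}
Then $J$ can be cut into at most $2^N$ closed intervals on each of which $f$ is almost increasing or almost decreasing.
\end{lemma}

\begin{proof}
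Call an interval $[b,c]\subset J$ a \emph{peak}, of height $h=\max_{[b,c]}f$, if $h>2\max(f(b),f(c))$. Suppose that there are $q\geq1$ pairwise disjoint peaks. Extend each two neighbouring ones to a point where $f$ is minimal on the closed gap between them. We obtain a block of $q$ adjacent peaks.

Select a highest peak of this block. Keep the larger of the two blocks on its sides, select a highest peak in it, and continue until nothing is left. In this way we select at least $\log_2(q+1)$ peaks. Choose $s$ in the last one.

Consider any selected peak, of height $h$. The block from which it was selected contains $s$, and $f\le h$ on that block. By \eqref{eq:shadow}, $|f-f_s|\le h/5$ on the peak. Thus $f_s<7h/10$ at its two ends, while $f_s\geq4h/5$ at some interior point. Hence the interior of the peak contains one of the at most $N-1$ points that separate the intervals of monotonicity of $f_s$. This shows that $q+1\le2^{N-1}$.

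Let $q$ be maximal. A family of compact intervals without $q+1$ disjoint members can be pierced by $q$ points (greedily for finite families, and by compactness in general). These points cut $J$ into at most $2^{N-1}$ closed intervals. None of them contains a peak, since a peak remains a peak when it is slightly shortened. Let $t^*$ be a minimum point of $f$ on one of them. For $t^*\le s\le t$ in this interval we have $f(s)\le2\max(f(t^*),f(t))=2f(t)$. The same argument applies to the left of $t^*$.
\end{proof}

\subsection{Exact trajectories}

\begin{theorem}\label{thm:finite}
Let $\lambda$ be a Lipschitz field on $\R\times\R^n$. Let $E\subset\R\times\R^n$ be a definable set, and let $g,h$ be real definable functions on $\R\times\R^n$, with $h$ bounded. There is $N$ such that for every trajectory $\gamma$ and every interval $I$ of length at most $1$:
\begin{enumerate}
\item[(a)] the set $\{t\in I:(t,\gamma(t))\in E\}$ has at most $N$ connected components;
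\item[(b)] after the removal of at most $N$ points from $I$, the function $g_\gamma(t)-\int^th_\gamma$ is continuous and monotone on each remaining interval.
\end{enumerate}
\end{theorem}

We need the following consequence of a theorem of Kurdyka and Parusi\'nski \cite{KPar}. That theorem states that every definable family of subsets of a Euclidean space is a finite union of definable families whose members are uniformly quasi-convex. This means that any two points of a member are joined, within it, by a piecewise $C^1$ arc whose length is at most a constant times their distance.

\begin{lemma}\label{lem:graphs}
Let $n\ge1$ and let $Z\subset\R\times\R^n$ be definable, of dimension at most $n$. There are a set $\Theta$ of boundedly many times and finitely many definable functions $\theta:\R\times\R^{n-1}\to\R$ with the following properties. Each $\theta$ is uniformly Lipschitz in the second variable, and continuous at every point with $t\notin\Theta$. The graphs $x_k=\theta(t,x')$ cover $Z\setminus(\Theta\times\R^n)$. Here $k$ depends on $\theta$, and $x'$ stands for the other coordinates of $x$.
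\end{lemma}

\begin{proof}
Put in $\Theta$ the boundedly many $t$ for which $\dim Z_t=n$, and regard the other values of $t$ as parameters. Decompose $Z$ into $C^1$ cells. At each point, the fibre of the cell has a unit normal vector, and some coordinate $k$ of this vector has modulus at least $n^{-1/2}$. Thus the tangent vectors at this point satisfy $|v_k|\le\sqrt n\,|v'|$. Subdivide the cells according to the least $k$ for which this inequality holds. Then decompose each part into $C^1$ cells, taking $x_k$ as the last coordinate. The fibres of the new cells are graphs of $C^1$ functions $\theta(t,\cdot)$ whose differentials are bounded by $\sqrt n$.

Split the domains of these functions into quasi-convex pieces. On each piece $D_t$ the function is $C$-Lipschitz. We extend it to $\R^{n-1}$ by the definable formula $\inf_{y\in D_t}(\theta(t,y)+C|x'-y|)$, and by $0$ if $D_t$ is empty.

Suppose that $\theta$ had a point of discontinuity $(t,y(t))$ for every $t$ in an interval. We may choose $y(t)$ definable. On a smaller interval both $y(t)$ and $\theta(t,y(t))$ are continuous. The Lipschitz bound then makes $\theta$ continuous at $(t,y(t))$, a contradiction. So there are boundedly many such $t$, and we add them to $\Theta$.
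\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:finite}]
We first show that (a), for all $E$, implies (b) in the same dimension. Take a cell decomposition such that $\lambda,g,h$ are $C^1$ on each cell. Let $\dot g(t,x)$ be the derivative of the restriction of $g$ to the cell of $(t,x)$ in the direction $(1,\lambda(t,x))$, if this vector is tangent to the cell. Otherwise put $\dot g(t,x)=0$. The function $\dot g$ is definable. Apply (a) to the intersections of the cells with $\{\dot g\ge h\}$ and $\{\dot g<h\}$. On an open interval where $(t,\gamma(t))$ stays in one of these sets, $\gamma$ is $C^1$ and $(1,\dot\gamma)$ is tangent to the cell. There $g_\gamma-\int h_\gamma$ has the derivative $(\dot g-h)_\gamma$, which does not change sign. This proves (b).

We prove (a) by induction on $n$. For $n=0$ it is the bound on the number of components in a definable family. Let $n\geq1$, and apply Lemma \ref{lem:graphs} to the boundary $Z$ of $E$. By removing boundedly many points from $I$, we may assume that $I$ is open, misses $\Theta$, and has length at most $\tau$. The small constant $\tau$ is fixed below.

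Consider one of the graphs, say $x_n=\theta(t,x')$, and set
$$\tilde\lambda(t,x')=\lambda\big(t,x',\theta(t,x')\big),\qquad f(t)=\big|\gamma_n(t)-\theta(t,\gamma'(t))\big| .$$
The first $n-1$ components of $\tilde\lambda$ form a Lipschitz field $\tilde\lambda'$ on $\R\times\R^{n-1}$. The function $f$ is continuous on $I$, and
$$|\dot\gamma-\tilde\lambda(t,\gamma')|\le\Lambda f .$$
For $s\in I$ let $\beta=(\beta',\beta_n)$ be the solution of $\dot\beta=\tilde\lambda(t,\beta')$, $\beta(s)=\gamma(s)$. Gronwall's inequality gives $|\gamma(t)-\beta(t)|\le C\int_{[s,t]}f$. Therefore $f_s(t)=|\beta_n(t)-\theta(t,\beta'(t))|$ satisfies
$$|f(t)-f_s(t)|\le C\tau\max_{[s,t]}f .$$
We choose $\tau$ so that $C\tau\le1/5$ for all the graphs.

Now $\beta'$ is a trajectory of $\tilde\lambda'$, and $\beta_n$ is a primitive of $\tilde\lambda_n(t,\beta'(t))$. By (b) in dimension $n-1$, with $g=\theta$ and $h=\tilde\lambda_n$, the continuous function $f_s$ is $N'$-monotone on every compact subinterval $J$ of $I$. The number $N'$ does not depend on $s$, $J$ or $\gamma$. So Lemma \ref{lem:peaks} applies. The zeros of an almost increasing or almost decreasing function form an interval. Hence $\{f=0\}$ has at most $2^{N'}$ components in every such $J$, and therefore in $I$.

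We do this for each graph. Then $I$ is cut into boundedly many points and intervals, and on each interval $(t,\gamma(t))$ either avoids all the graphs or stays in one of them. In the first case it avoids $Z$, so it stays in $E$ or in the complement of $E$. In the second case $\gamma'$ is a trajectory of $\tilde\lambda'$, and we apply the inductive assumption to the set $\{(t,x'):(t,x',\theta(t,x'))\in E\}$.
\end{proof}

\begin{ex}
The Lipschitz condition cannot be replaced by a H\"older condition. Let $0<\nu<1$ be rational. The field $iz|z|^{-\nu}$ on the unit disc is semialgebraic and H\"older of exponent $1-\nu$. Its trajectory through $z$ makes $|z|^{-\nu}/2\pi$ turns per unit of time.
\end{ex}

\begin{cor}
Let $A:\R^{1+n}\to\D_{d,K}$ be definable and let $\lambda$ be a Lipschitz field. There is a definable $T(t,x)$, with $\|T^{\pm1}\|\le K$, that diagonalizes $A$ and has uniformly bounded variation along all trajectories of $\lambda$ over time intervals of length $1$. On such an interval the multiplicities of the joint eigenvalues change a bounded number of times.
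\end{cor}

\begin{proof}
Choose $T$ by definable choice. Apply Theorem \ref{thm:finite} to the real and imaginary parts of its entries, and to the sets where the multiplicities are constant.
\end{proof}

\subsection{Perturbed trajectories}
A signal carried by a system may switch from one characteristic speed to another. The next result allows for this. The velocity may be perturbed by $O(\delta)$, provided that the function we observe varies in $x$ on the scale $\delta$.

\begin{prop}\label{prop:var}
Let $\lambda$ be a Lipschitz field. Let $\delta>0$ and $g$ be continuous definable functions on $\R\times\R^n$, with $g$ bounded and possibly vector valued. Suppose that
$$|\delta(t,x)-\delta(t,y)|\le\Lambda|x-y|,\qquad|g(t,x)-g(t,y)|\le\Lambda\frac{|x-y|}{\delta(t,x)} .$$
Then there is $C$ such that $\Var g_\gamma\le C$ for every Lipschitz curve $\gamma$, defined on a compact interval of length at most $1$, with
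$$|\dot\gamma-\lambda(t,\gamma)|\le\Lambda\,\delta(t,\gamma)\quad\text{almost everywhere.}$$
\end{prop}

\begin{proof}
We may assume that $g$ is real valued. Put $f=\delta_\gamma$, and let $\gamma_s$ be the trajectory of $\lambda$ with $\gamma_s(s)=\gamma(s)$. By Gronwall's inequality,
\begin{equation}\label{eq:gron}
|\gamma_s(t)-\gamma(t)|\le C\int_{[s,t]}f .
\end{equation}
By Theorem \ref{thm:finite}(b), the functions $f_s=\delta_{\gamma_s}$ and $G_s=g_{\gamma_s}$ are $N$-monotone, with a uniform $N$. After cutting the interval into boundedly many short ones, we get \eqref{eq:shadow} from \eqref{eq:gron}. By Lemma \ref{lem:peaks} and the symmetry $t\mapsto-t$, it is enough to treat an interval $[t_0,t_1]$ on which \eqref{eq:shadow} holds and $f$ is almost increasing.

Let $t_0\le s\le s'\le t\le t_1$. By \eqref{eq:shadow} we have $f_s(t)\ge\frac35f(t)$. Since $\gamma_s$ and $\gamma_{s'}$ are trajectories, \eqref{eq:gron} gives
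$$|\gamma_s(t)-\gamma_{s'}(t)|\le C|\gamma_s(s')-\gamma(s')|\le C(s'-s)f(t).$$
By the assumption on $g$ it follows that
\begin{equation}\label{eq:G}
|G_s(t)-G_{s'}(t)|\le C(s'-s)\qquad\text{for }t\in[s',t_1].
\end{equation}

Put $\Phi(s)=\Var_{[s,t_1]}G_s$, so that $0\le\Phi\le2N\sup|g|$. The variation of $G_{s'}$ on $[s',t_1]$ is a sum of at most $N$ increments. Comparing each of them with the same increment of $G_s$, by means of \eqref{eq:G}, we obtain
$$\Phi(s')\le\Var_{[s',t_1]}G_s+2NC(s'-s)\le\Phi(s)-|G_s(s')-G_s(s)|+2NC(s'-s).$$
Now $g_\gamma(s)=G_s(s)$ and $g_\gamma(s')=G_{s'}(s')$. One more use of \eqref{eq:G} gives
$$|g_\gamma(s')-g_\gamma(s)|\le\Phi(s)-\Phi(s')+(2N+1)C(s'-s).$$
The sum of the right-hand sides over a partition of $[t_0,t_1]$ telescopes. This ends the proof.
\end{proof}

\section{Reduction of commuting matrices}

\subsection{A global form of Hensel's Lemma}
The following lemma takes the place of \cite[Lemma 2.1]{PR}. The local splittings are cut off, so that each of them is defined everywhere. Consider the compact set
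$$\mathcal S=\{H\in\D_{d,K}:m(H)=0,\ |H|\le1\}.$$

\begin{lemma}\label{lem:split}
Let $d\ge2$. There are constants $K',C$ and finitely many semialgebraic Lipschitz maps
$$F_\alpha:\mathcal S\to Mat_{d_\alpha,d}(\C),\qquad B_\alpha:\mathcal S\to\D_{d_\alpha,K'},\qquad1\le d_\alpha<d,$$
such that for all $H\in\mathcal S$, $v\in\C^d$ and all $\alpha,j$,
$$|v|\le C\max_\alpha|F_\alpha(H)v|,\qquad|F_\alpha(H)H_j-B_{\alpha,j}(H)F_\alpha(H)|\le C(1-|H|).$$
\end{lemma}

\begin{proof}
Let $H^0\in\mathcal S$ with $|H^0|=1$. Some component $H^0_k$ is nonzero. It is diagonalizable and has trace zero, so it has at least two distinct eigenvalues. Fix one of them, of multiplicity $d'<d$. For tuples $H$ near $H^0$, let $\Pi(H)$ be the Riesz projection of $H_k$ associated with the nearby eigenvalues. It is analytic and semialgebraic in $H$.

Write $\Pi(H^0)=UU'$ with $U'U=I_{d'}$, and put
$$F=U'\Pi,\qquad G=\Pi U(U'\Pi U)^{-1},\qquad B_j=FH_jG .$$
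Then $FG=I_{d'}$ and $GF=\Pi$. If $H\in\mathcal S$, then $\Pi$ commutes with every $H_j$, so that $B_jF=FH_j$. Moreover, if $T$ diagonalizes $H$, then $T\Pi T^{-1}=\iota\iota^*$, where $\iota:\C^{d'}\to\C^d$ is a coordinate inclusion. The matrix $\iota^*TG$, whose inverse is $FT^{-1}\iota$, diagonalizes $B$. Thus $B\in\D_{d',K'}$ for a constant $K'$.

Take semialgebraic Lipschitz cut-offs $\chi,\tilde\chi\geq0$, supported in a small ball around $H^0$, with $\chi(H^0)=1$ and $\tilde\chi=1$ on the support of $\chi$. Each eigenvalue of $H_k^0$ provides a pair $(\chi F,\tilde\chi B)$ that satisfies the second inequality with left-hand side zero. Where $\chi>0$, the matrices $\chi F$ obtained in this way have no common kernel. Finitely many of the sets $\{\chi>0\}$ cover $\mathcal S\cap\{|H|=1\}$.

To the resulting pairs we add the $d$ pairs $((1-|H|)e_i^*,0)$, with $d_\alpha=1$, where $e_i^*$ are the coordinate forms. They also satisfy the second inequality. Now the $F_\alpha(H)$ have no common kernel at any point of $\mathcal S$, and the first inequality follows by compactness.
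\end{proof}

\subsection{Dissipative systems of eigenvectors}

\begin{theorem}\label{thm:frame}
Let $A:\R^{1+n}\to\D_{d,K}$ be definable, bounded and Lipschitz. There are a constant $C$, bounded definable row vectors $\ell_1,\dots,\ell_R$ and bounded definable maps $\mu_1,\dots,\mu_R:\R^{1+n}\to\R^n$ such that
$$\ell_rA_j=\mu_{r,j}\,\ell_r,\qquad|v|\le C\max_r|\ell_rv|\quad(v\in\C^d),$$
and such that the following holds. For every $1\le p<\infty$ there are measurable weights $C^{-p}\le w_r\le1$ for which
\begin{equation}\label{eq:onesided}
\partial_t\sum_rw_r|\ell_rv|^p+\dv\sum_rw_r|\ell_rv|^p\mu_r\le0\qquad\text{for all }v\in\C^d,
\end{equation}
in the sense of distributions on $\Omega$.

In particular, there is a bounded, uniformly positive, measurable Hermitian matrix $S$ on $\Omega$ such that the $SA_j$ are Hermitian and $\partial_tS+\sum_j\partial_j(SA_j)\le0$.
\end{theorem}

A Lipschitz basis of left eigenvectors, with Lipschitz inverse, would satisfy \eqref{eq:onesided} with $w_r=e^{-Cpt}$. In this sense \eqref{eq:onesided} is a one-sided Lipschitz estimate. We allow $R>d$, and the $\ell_r$ may vanish at some points.

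The theorem is the limit of an approximate statement, which is better suited to induction. Let $L$ be the operator \eqref{eq:L}. For $p=1$ we use the convention $0^0=1$.

\begin{prop}\label{prop:approx}
Let $A$ be as in Theorem \ref{thm:frame}. There are $R$ and $C$ with the following property. For every $\e\in(0,1]$ there are row vectors $\ell_r$ and vectors $\mu_r\in\R^n$, depending definably on $(\e,t,x)$, and Borel functions $W_r:\Omega\to[0,C]$, $r=1,\dots,R$, such that:
\begin{enumerate}
\item[(i)] $C^{-1}|v|\le\max_r|\ell_rv|\le C|v|$ for $v\in\C^d$;
\item[(ii)] $|\mu_r-m(A)|\le C(|A^\circ|+\e)$ and $|\ell_rA_j-\mu_{r,j}\ell_r|\le C\e$;
\item[(iii)] if $1\le p<\infty$, $u:\Omega\to\C^d$ is locally Lipschitz and $z_r=e^{-W_r}\ell_ru$, then, in the sense of distributions,
\begin{equation}\label{eq:energy}
\partial_t|z|_p^p+\dv\sum_r|z_r|^p\mu_r\le Cp\,|z|_p^{p-1}\big(|Lu|+\e|\nabla u|\big).
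\end{equation}
\end{enumerate}
\end{prop}

\begin{proof}
We use induction on $d$, for all $K$ and all definable families at once. If $d=1$, then $A$ is a real vector field. We take $R=1$, $\ell_1=1$, $\mu_1=A$ and $W_1=t\,\|\dv A\|_{L^\infty}$. Let $d\ge2$. In what follows $\e$ is one of the auxiliary parameters, so no constant depends on it.

\smallskip
\emph{Step 1. Systems of smaller size.} Put
$$\lambda=m(A),\qquad\delta=\max(|A^\circ|,\e),\qquad H=A^\circ/\delta\in\mathcal S .$$
For $P,Q\in\R^{1+n}$ we have
$$\delta(P)\big(H(P)-H(Q)\big)=A^\circ(P)-A^\circ(Q)+H(Q)\big(\delta(Q)-\delta(P)\big).$$
Hence $|H(P)-H(Q)|\le C|P-Q|/\delta(P)$. With the maps of Lemma \ref{lem:split}, define
$$F^\alpha=F_\alpha(H),\qquad A^\alpha=\lambda I+\delta B_\alpha(H),\qquad F=(F^\alpha)_\alpha .$$
Then $F$ is bounded and
\begin{equation}\label{eq:F}
|F(P)-F(Q)|\le C|P-Q|/\delta(P).
\end{equation}
The same estimate holds for $B_\alpha(H)$. It follows that the definable maps $A^\alpha:\R^{1+n}\to\D_{d_\alpha,K'}$ are bounded and Lipschitz, uniformly in $\e$. Since $\delta(1-|H|)\le\e$, we also have
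\begin{equation}\label{eq:inter}
|F^\alpha A_j-A^\alpha_jF^\alpha|\le C\e .
\end{equation}

Apply the inductive assumption to each $A^\alpha$, with the same value of $\e$. We get $\ell^\alpha_r$, $\mu^\alpha_r$ and $W^\alpha_r$. The new row vectors are the products $\ell^\alpha_rF^\alpha$, indexed by the pairs $(\alpha,r)$, and the new velocities are the $\mu^\alpha_r$. Property (i) follows from Lemma \ref{lem:split}. As $|A^\alpha-\lambda I|\le C\delta$, there is $C_1\geq1$ such that
\begin{equation}\label{eq:mu}
|\mu^\alpha_r-\lambda|\le C_1\delta .
\end{equation}
Together with \eqref{eq:inter} this gives (ii).

\smallskip
\emph{Step 2. The coupling.} Let $X=\partial_t+\lambda\cdot\nabla$ and $c=1+|XF|$. For fixed $\e$ the map $F$ is Lipschitz, so $c$ is a bounded function. Let $L^\alpha$ be the operator with coefficients $A^\alpha$. Almost everywhere,
$$L^\alpha(F^\alpha u)=F^\alpha Lu+\sum_j(A^\alpha_jF^\alpha-F^\alpha A_j)\partial_ju+\Big(XF^\alpha+\delta\sum_jB_{\alpha,j}(H)\,\partial_jF^\alpha\Big)u .$$
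By \eqref{eq:F} we have $\e|\nabla F|\le\delta|\nabla F|\le C$. With \eqref{eq:inter} this yields
$$|L^\alpha(F^\alpha u)|+\e|\nabla(F^\alpha u)|\le C\big(|Lu|+\e|\nabla u|+c|u|\big).$$
Put $y_{\alpha r}=e^{-W^\alpha_r}\ell^\alpha_rF^\alpha u$, so that $|u|\le C|y|_p$ for all $p$. Adding the inequalities \eqref{eq:energy} for the systems $L^\alpha$, we find a constant $C_2$, independent of $p$, such that
\begin{equation}\label{eq:coupled}
\partial_t|y|_p^p+\dv\sum_{\alpha,r}|y_{\alpha r}|^p\mu^\alpha_r\le C_2p\,|y|_p^{p-1}\big(|Lu|+\e|\nabla u|\big)+C_2p\,c\,|y|_p^p .
\end{equation}
The function $c$ is not bounded uniformly in $\e$. We remove the last term by means of a weight.

\smallskip
\emph{Step 3. The weight.} Call a curve \emph{admissible} if it solves
$$\dot\gamma=\lambda(t,\gamma)+2C_1\delta(t,\gamma)\,b(t)$$
for some measurable $b:[0,1]\to\R^n$ with $|b|\le1$. For $(t,x)\in\Omega$ let
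$$V(t,x)=\sup\big\{\Var_{[0,t]}F_\gamma:\ \gamma\text{ admissible},\ \gamma(t)=x\big\}.$$
By \eqref{eq:F} and Proposition \ref{prop:var}, we have $0\le V\le C$, \emph{uniformly in $\e$}. For fixed $b$ the curve depends continuously on $(t,x)$. So $V$ is a supremum of continuous functions, and in particular it is Borel.

Let $\rho_\eta\geq0$ be a mollifier on $\R^{1+n}$, supported in the ball of radius $\eta$, where $\eta$ is small compared with $\e$. Let $P\in\Omega$ be at distance more than $2\eta$ from $\partial\Omega$, and let $\mu\in\R^n$ satisfy $|\mu-\lambda(P)|\le C_1\delta(P)$. Since $\delta\geq\e$, we have $|\mu-\lambda|\le2C_1\delta$ on the ball of radius $2\eta$ around $P$. So the segments of direction $(1,\mu)$ in this ball are admissible. Appending them to admissible curves, we get
$$V\big(Q+h(1,\mu)\big)-V(Q)\ge\big|F\big(Q+h(1,\mu)\big)-F(Q)\big|$$
for $|Q-P|\le\eta$ and small $h>0$. Integrate against $\rho_\eta(P-Q)\,dQ$, divide by $h$ and let $h\to0$. On the same ball,
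$$|(\partial_t+\mu\cdot\nabla)F|\ge|XF|-2C_1\delta|\nabla F|\ge c-C_3$$
for a constant $C_3\geq0$. Hence the function $W=V+C_3t$ satisfies $0\le W\le C$ and
\begin{equation}\label{eq:W}
(\partial_t+\mu\cdot\nabla)(W*\rho_\eta)(P)\ge(c*\rho_\eta)(P).
\end{equation}

\smallskip
\emph{Step 4. Conclusion.} Multiply \eqref{eq:coupled} by the smooth positive function $\varphi_\eta=\exp(-C_2p\,W*\rho_\eta)$, and move it inside the derivatives. This adds to the right-hand side the term
$$\sum_{\alpha,r}|y_{\alpha r}|^p\,(\partial_t+\mu^\alpha_r\cdot\nabla)\varphi_\eta\le-C_2p\,(c*\rho_\eta)\,\varphi_\eta\,|y|_p^p ,$$
where we have used \eqref{eq:mu} and \eqref{eq:W}. Let $\eta\to0$, with $\e$ fixed. Then $W*\rho_\eta\to W$ and $c*\rho_\eta\to c$ boundedly and almost everywhere, so the two terms containing $c$ cancel in the limit. Since $W\ge0$, we obtain \eqref{eq:energy} for $z=e^{-C_2W}y$, that is, for the weights $W^\alpha_r+C_2W$.
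\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:frame}]
The $\ell_r$ and $\mu_r$ of Proposition \ref{prop:approx} are bounded and definable in $\e$. Hence they converge at every point, as $\e\to0$, to definable limits. By (i) and (ii) these limits satisfy the first two assertions. For fixed $p$, the functions $e^{-pW_r}$ converge weak-$*$ in $L^\infty(\Omega)$, along a sequence $\e\to0$, to weights $w_r$ with the required bounds. If $u=v$ is constant, the right-hand side of \eqref{eq:energy} vanishes, and we get \eqref{eq:onesided} in the limit. For the last claim take $p=2$ and $S=\sum_rw_r\ell_r^*\ell_r$.
\end{proof}

\section{The Cauchy problem}

\begin{theorem}\label{thm:cauchy}
Let $A:\R^{1+n}\to\D_{d,K}$ be definable, bounded and Lipschitz. There are constants $C$ and $\sigma$ with the following property. Let $x_0\in\R^n$, $\rho>0$ and $D_t=\{x:|x-x_0|<\rho-\sigma t\}$. Then for all $1\le p\le\infty$, all $0\le t_1\le t_2\le1$ and all locally Lipschitz $u$ on $\overline\Omega$,
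\begin{equation}\label{eq:cone}
\|u(t_2)\|_{L^p(D_{t_2})}\le C\Big(\|u(t_1)\|_{L^p(D_{t_1})}+\int_{t_1}^{t_2}\|Lu(t)\|_{L^p(D_t)}\,dt\Big).
\end{equation}
\end{theorem}

\begin{proof}
Let $p<\infty$. We use Proposition \ref{prop:approx}. By (ii) there is $\sigma$ with $|\mu_r|\le\sigma$ for all $r$ and $\e$. Let $\chi:\R\to[0,1]$ be Lipschitz, nonincreasing, and zero on $[\rho,\infty)$. The function $\psi=\chi(|x-x_0|+\sigma t)$ satisfies $\partial_t\psi+\mu_r\cdot\nabla\psi\le0$. Put
$$\mathcal E(t)=\int\psi\,|z|_p^p\,dx,\qquad\phi(t)=\big\||Lu(t)|+\e|\nabla u(t)|\big\|_{L^p(D_t)} .$$
By \eqref{eq:energy} and H\"older's inequality, $\mathcal E'\le Cp\,\mathcal E^{1-1/p}\phi$ in the sense of distributions. Hence, for almost all $t_1<t_2$,
$$\mathcal E(t_2)^{1/p}\le\mathcal E(t_1)^{1/p}+C\int_{t_1}^{t_2}\phi\,dt .$$
Now $C^{-1}|u|\le|z|_p\le C|u|$, with $C$ independent of $p$ and $\e$. We replace $z$ by $u$ at the cost of this constant. The resulting inequality holds for all $t_1\le t_2$, because $u$ is continuous. Let $\e\to0$, and let $\chi$ increase to the indicator function of $(-\infty,\rho)$. This gives \eqref{eq:cone}. The case $p=\infty$ follows by letting $p\to\infty$.
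\end{proof}

\begin{cor}\label{cor:exist}
Let $A$ be as in Theorem \ref{thm:cauchy}, let $A_0$ be a bounded measurable matrix on $\Omega$, and let $1\le p\le\infty$. For all $u_0\in L^p(\R^n)$ and $f\in L^1_tL^p_x(\Omega)$, the problem
$$(L+A_0)u=f,\qquad u(0)=u_0,$$
has a unique weak solution $u\in L^\infty_tL^p_x(\Omega)$. It satisfies $\|u\|_{L^\infty_tL^p_x}\le C(\|u_0\|_{L^p}+\|f\|_{L^1_tL^p_x})$, and it propagates with speed at most $\sigma$.
\end{cor}

\begin{proof}
This is the classical argument of Friedrichs \cite{F}. By Gronwall's inequality, \eqref{eq:cone} holds for $L+A_0$. After the change $t\mapsto1-t$, the formal adjoint of $L+A_0$ has principal coefficients $-A^*\in\D_{d,K}$ and a bounded term of order zero. So it satisfies \eqref{eq:cone} too. For $p>1$, this estimate with the conjugate exponent and the Hahn--Banach theorem give a weak solution with the stated bound.

Let $u$ be any weak solution, and let $u_\eta$ be its mollification in $x$. By Friedrichs' commutator lemma, $(L+A_0)u_\eta\to f$ in $L^1$ on bounded sets. The function $u_\eta$ is of class $W^{1,1}$ in $t$ with values in $C^1_{loc}$, and \eqref{eq:cone} extends to such functions by density. Hence $u$ satisfies the estimate with $p=1$ in every cone. This gives uniqueness and the finite speed of propagation. It also gives existence for $p=1$, by approximation of the data.
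\end{proof}

\section{The real analytic case}

\begin{theorem}\label{thm:main}
Let $A_1,\dots,A_n$ be complex $d\times d$ matrices, real analytic on an open set $\mathcal U\subset\R^{1+n}$. Let $1\le p\le\infty$, $p\ne2$. The following are equivalent:
\begin{enumerate}
\item[(i)] every point of $\mathcal U$ has an open neighbourhood $\omega$ such that \eqref{eq:est} holds, with some constant $C$, for all $u\in C_c^\infty(\omega)$;
\item[(ii)] every point of $\mathcal U$ has a neighbourhood on which $A$ takes its values in some $\D_{d,K}$; that is, the $A_j$ commute and are locally uniformly diagonalizable with real eigenvalues.
\end{enumerate}
If they hold, then near every point $L$ coincides with an operator to which Theorem \ref{thm:cauchy} and Corollary \ref{cor:exist} apply. In particular, the Cauchy problem is locally well posed in every $L^q$, $1\le q\le\infty$, for every bounded lower order term.
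\end{theorem}

\begin{proof}
Assume (ii). Take a small closed cube centred at the given point, and compose $A$ with the nearest point projection onto this cube. The result is bounded, Lipschitz and globally subanalytic, and it takes its values in $\D_{d,K}$. After a translation in time, Theorem \ref{thm:cauchy} gives (i) and the last assertion.

The converse is essentially Brenner's theorem \cite{B1,B2}. We give the argument in order to see that $K$ is locally uniform. Assume (i), fix $(t_0,x_0)\in\omega$, and put $A(\xi)=\sum_j\xi_jA_j(t_0,x_0)$. Apply \eqref{eq:est} to $U((t-t_0)/h,(x-x_0)/h)$ and let $h\to0$. We find that the operator with coefficients frozen at $(t_0,x_0)$ satisfies \eqref{eq:est} on $\R^{1+n}$, with the same $C$. By cutting off, this extends to smooth functions $U$ that are rapidly decreasing in $x$.

Take $U=\chi(hx)e^{ix\cdot\xi}e^{-itA(\xi)}v$ with $\chi\in C_c^\infty$, and let $h\to0$. This gives $\|e^{-itA(\xi)}\|\le C$ for $t\geq0$ and all $\xi$, hence for all real $t$. So $A(\xi)$ is diagonalizable with real eigenvalues $\tau$. Its spectral projections are the mean values in $t$ of the $e^{it(A(\xi)-\tau)}$, and so they have norm at most $C$.

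On some ball of $\R^n$ the distinct eigenvalues $\tau_k(\xi)$ are analytic and have analytic eigenvectors $v_k(\xi)\neq0$. Let $Q$ be the quadratic term of the Taylor series of $\tau_k$ at a point $\xi_0$ of this ball. For $\hat\varphi\in C_c^\infty$, consider the solution whose Fourier transform in $x$ is
$$\hat\varphi\big((\xi-\xi_0)/h\big)\,e^{-it\tau_k(\xi)}\,v_k(\xi).$$
Apply the estimate between the times $0$ and $s/h^2$. Translate and dilate in $x$, and let $h\to0$. We obtain
$$\|e^{-isQ(D)}\varphi\|_{L^p}\le C\|\varphi\|_{L^p}\qquad\text{for all }s\geq0 .$$
By density this holds for all Schwartz functions. Since $p\ne2$, testing on complex Gaussians shows that $Q=0$. Thus $\tau_k$ is affine and, being homogeneous, it is linear: $\tau_k(\xi)=\mu_k\cdot\xi$.

It follows that $\prod_k(A(\xi)-\mu_k\cdot\xi)=0$ for all $\xi$. So, outside a finite union of hyperplanes, the spectral projections are
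$$\Pi_k(\xi)=\prod_{l\ne k}\frac{A(\xi)-\mu_l\cdot\xi}{(\mu_k-\mu_l)\cdot\xi} .$$
A bounded rational function whose denominator is a product of real linear forms is a polynomial, and therefore it is constant. Hence $A(\xi)=\sum_k(\mu_k\cdot\xi)\Pi_k$, with constant complementary projections of norm at most $C$. Choosing orthonormal bases of their images, we see that $A(t_0,x_0)\in\D_{d,K}$, where $K$ depends only on $C$ and $d$.
\end{proof}

\begin{cor}\label{cor:normal}
A symmetric hyperbolic system \eqref{eq:L} with real analytic coefficients satisfies \eqref{eq:est} locally, for a given $p\ne2$, if and only if the $A_j$ commute. In particular, for a real analytic matrix $M(t,z)$, $z=x_1+ix_2$, the operator $\partial_t+M\partial_z+M^*\partial_{\bar z}$ has this property if and only if $M$ is normal at every point.
\end{cor}

\begin{proof}
Commuting Hermitian tuples lie in $\D_{d,1}$. The coefficients of the last operator are $(M+M^*)/2$ and $(M-M^*)/2i$, and they commute exactly when $M$ is normal.
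\end{proof}

\begin{ex}\label{ex:sing}
Consider the matrices
$$M=\begin{pmatrix}0&z&0\\0&0&z\\\bar z&0&0\end{pmatrix},\qquad M'=\begin{pmatrix}0&x_1^2+x_2^2\\x_1^2+2x_2^2&0\end{pmatrix}.$$
The first one is normal. Its eigenvalues are the cube roots of $z|z|^2$, and they cannot be chosen continuous near $0$. The second one is uniformly diagonalizable with real eigenvalues. Every symmetrizer $S$ of $M'$ satisfies $s_{11}/s_{22}=(x_1^2+2x_2^2)/(x_1^2+x_2^2)$, so none is continuous at $0$. Corollary \ref{cor:normal} applies to $M$. Theorem \ref{thm:main} applies to $A_j=a_jI+b_jM'$, for arbitrary real valued analytic functions $a_j,b_j$ of $(t,x)$.
\end{ex}

\begin{ex}\label{ex:smooth}
Theorem \ref{thm:main} fails for $C^\infty$ coefficients, as the following variant of the examples of \cite{St,T} shows. Let $n=1$ and
$$J=\begin{pmatrix}0&1\\1&0\end{pmatrix},\qquad J'=\begin{pmatrix}0&2\\1/2&0\end{pmatrix}.$$
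Take disjoint time intervals $I_k$ converging to $0$. On $I_k$ let $A(t)$ consist of $2k$ successive bumps, which are multiples of $J$ and of $J'$ alternately, each with a nonnegative scalar factor of integral $\kappa_k$. Put $A=0$ elsewhere. If $\kappa_k$ decreases fast enough, then $A$ is smooth, and it satisfies (ii).

Since $J^2=J'^2=I$, the amplitude of a plane wave of frequency $\pi/(2\kappa_k)$ is multiplied across $I_k$ by $(-J'J)^k=\pm\operatorname{diag}(2^k,2^{-k})$. A fixed cut-off in $x$ contributes only $O(k2^k\kappa_k)$ to the integral in \eqref{eq:est}. Hence (i) fails at $t=0$, for every $p$.
\end{ex}

\end{document}
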